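\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eu}[1]{\mathfrak{#1}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The equation $X^n-1=BZ^n$]{A short proof of the theorem of
Bartolom\'e and Mih\u{a}ilescu on $X^n-1=BZ^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be an odd prime not dividing $\varphi(\rad(B))$. Bartolom\'e
and Mih\u{a}ilescu showed that a nontrivial solution of $X^n-1=BZ^n$
has $B=n^e|X-1|$ with $e\in\{0,1\}$, and is subject to the class
number criteria known for the diagonal Nagell--Ljunggren equation. We
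replace their argument by a short proof that the solutions of the
latter equation satisfy $\log|X|=O(n^{3/5}\log n)$. It uses the box
principle and one determinant. The same bound implies that the
diagonal equation has finitely many nontrivial solutions, even when
the prime $n$ varies.
\end{abstract}

\maketitle

\section{Introduction}
For an integer $B>1$ put $\varphi^*(B)=\varphi(\rad(B))$, and let $n$
be an odd prime with
\begin{equation}\label{nosplit}
(n,\varphi^*(B))=1 .
\end{equation}
Equivalently, no prime divisor of $B$ is congruent to $1$ modulo $n$.
Write $h^+h^-$ for the class number of the $n$-th cyclotomic field,
$h^+$ being that of its maximal real subfield. Let $i_r(n)$ count the
Bernoulli numbers $B_2,B_4,\ldots,B_{n-3}$ whose numerator is divisible
by $n$. As in \cite{BM1}, condition CF consists of two parts:
\begin{enumerate}[I.]
\item $n\nmid h^+$;
\item $i_r(n)<\sqrt n-1$.
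\end{enumerate}
By the computations of Buhler and Harvey \cite{BH}, both hold for every
odd prime $n\le 163\cdot10^6$.

Our subject is the binary Thue equation
\begin{equation}\label{bin}
X^n-1=BZ^n ,
\end{equation}
and we call an integer solution \emph{nontrivial} if $|Z|\ge2$. Bennett
\cite{Be} proved that for given $B$ and $n$ there is at most one
solution in positive integers. Families whose coefficients have
prescribed small prime factors are solved in \cite{BGMP}. Under
\eqref{nosplit}, a solution of \eqref{bin} gives a solution of the
diagonal Nagell--Ljunggren equation
\begin{equation}\label{dn}
\frac{X^n-1}{X-1}=n^eY^n,\qquad
e=\begin{cases}1&\text{if } X\equiv1 \bmod n,\\
0&\text{otherwise.}\end{cases}
\end{equation}
Starting from this, Bartolom\'e and Mih\u{a}ilescu
\cite[Theorem 1.2]{BM1} obtained the following result.

\begin{theorem}\label{tbin}
Let $B>1$ and the odd prime $n$ satisfy \eqref{nosplit}. Let $(X,Z)$ be
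a nontrivial solution of \eqref{bin} such that $(X,Z;B,n)$ is neither
$(18,7;17,3)$ nor $(-19,-7;20,3)$, and define $e$ as in \eqref{dn}.
Then:
\begin{enumerate}[A.]
\item $n>163\cdot10^6$.
\item $X-1=\pm B/n^e$ and $B<n^n$.
\item If $X\not\equiv0,\pm1\bmod n$, then CF~II fails, and
$r^{n-1}\equiv1\bmod n^2$ for every divisor $r$ of $X(X^2-1)$, in
particular for $r=2$ and $r=3$. If $X\equiv0,\pm1\bmod n$, then CF~I
fails.
\end{enumerate}
\end{theorem}

The statement printed in \cite{BM1} does not exclude $n=2$ and lists
only the first exception. Both amendments are necessary, since
$3^2-1=2\cdot2^2$ and $(-19)^3-1=20\cdot(-7)^3$, while
$\varphi^*(2)=1$ and $\varphi^*(20)=4$.

Points A and C follow at once from Mih\u{a}ilescu's earlier criteria
for \eqref{dn} \cite{Mi2}. Like \cite{BM1}, we quote these criteria and
do not reprove them. The work of \cite{BM1} lies in point B: one has
$n^e(X-1)=BC^n$ for an integer $C$, and must show that $C=\pm1$. The
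proof there starts from the bound $|X|<4(n-2)^n$ of \cite{Mi2} and
excludes each remaining prime $p\mid C$ by a $p$-adic construction. It
needs Jacobi sums, the decomposition group of $p$, a Stickelberger
element with prescribed moments, found through Voronoi's congruences,
and a separate treatment of $p\le5$. We replace both the bound and the
construction by one estimate, which leaves no room for a factor $p^n$.

\begin{theorem}\label{bound}
If $n>1000$ is prime, every integer solution of \eqref{dn} satisfies
\[ |X|\le(16n)^{26n^{3/5}} . \]
\end{theorem}

The proof uses only textbook facts on cyclotomic fields, and no result
of \cite{BM1} or \cite{Mi2}. With linear forms in logarithms, which
play no part in our proofs of the two theorems, it has a further
consequence.

\begin{corollary}\label{finite}
Equation \eqref{dn} has finitely many solutions $(X,Y,n)$ with
$|X|\ge3$ and $n$ an odd prime. Equation \eqref{bin} has finitely many
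nontrivial solutions $(X,Z;B,n)$ with $n$ an odd prime satisfying
\eqref{nosplit}. All of them are effectively bounded.
\end{corollary}

Bennett and Levin \cite{BL} record finiteness in the diagonal case as
an open problem. The preprint \cite{BM2} announces the much stronger
assertion that the homogeneous form of \eqref{dn} has no nontrivial
solutions for $n>3$, which includes Fermat's Last Theorem. We have not
verified that assertion and do not use it.

\begin{remark}
Expanding $n$-th roots in binomial series and estimating a norm is the
cyclotomic form of Runge's method, familiar from Catalan's equation
\cite{Mi1,Bi}. The box principle is applied in \cite{Bi} to the root of
unity that arises at a single complex place. Cancelling Taylor
coefficients by a linear combination, and testing the coefficient
matrix at the prime above $n$, are ideas taken from \cite{BM1,Mi2}. We
add two observations. First, $h^-$ is small enough for the box principle
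to remove the ideal classes and also the roots of unity at one tenth of
all complex places. Second, the coefficient matrix is regular for
\emph{any} exponents that are distinct modulo $n$, so it does not
matter which ones the box principle delivers.
\end{remark}

Section 2 contains the reduction to \eqref{dn}, the quoted criteria and
three short lemmas. Theorems \ref{bound} and \ref{tbin} are proved in
Section 3. Section 4 treats composite exponents and Corollary
\ref{finite}. The Appendix recalls the proof of the classical bound for
$h^-$.

\section{Preliminary results}
Let $\zeta\in\C$ be a primitive $n$-th root of unity, $\K=\Q(\zeta)$,
$G=\Gal(\K/\Q)$ and $m=(n-1)/2$. The element $\sigma_a\in G$ sends
$\zeta$ to $\zeta^a$, and a bar denotes complex conjugation.

\subsection{Reduction to the diagonal Nagell--Ljunggren equation}
The following factorization is classical.

\begin{lemma}\label{link}
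\begin{enumerate}[\rm(a)]
\item Under \eqref{nosplit}, a nontrivial solution of \eqref{bin} has
$|X|\ge3$ and $Z=CY$, where $C,Y\in\Z$, the pair $(X,Y)$ solves
\eqref{dn}, and
\begin{equation}\label{C}
n^e(X-1)=BC^n .
\end{equation}
\item If $(X,Y)$ solves \eqref{dn} and $|X|\ge2$, then $0<Y<|X|$.
Moreover, there are integral ideals $\eu A_1,\ldots,\eu A_m$ of $\K$,
each of norm $Y$, such that $\mu_c=(X-\zeta^c)/(X-\zeta^{-c})$
generates $(\eu A_c/\overline{\eu A}_c)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $|X|^n\ge2^{n+1}-1$, so $|X|\ge3$. In both parts,
consider $\alpha_c=(X-\zeta^c)/(1-\zeta^c)^e$ for $0<c<n$. These are
conjugate algebraic integers. Modulo $1-\zeta$ they are congruent to
$X-1$ if $e=0$ and to $1$ if $e=1$, so they are prime to $n$. They are
pairwise coprime, since a common divisor of $\alpha_c$ and $\alpha_d$
divides $\zeta^c-\zeta^d$. Their product is $F=(X^n-1)/(n^e(X-1))$, and
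$0<F<|X|^n$. If $F=Y^n$, it follows that $(\alpha_c)=\eu A_c^n$ with
$\eu A_c$ of norm $Y$. This gives (b), because $\mu_c$ differs from
$\alpha_c/\overline\alpha_c$ by a unit.

Let $q$ be a prime dividing $F$. Then $q\ne n$, and $q\nmid X-1$
because $n^eF\equiv n\bmod (X-1)$. Hence $X$ has order $n$ modulo $q$,
so $q\equiv1\bmod n$ and, by \eqref{nosplit}, $q\nmid B$. Now
$F\cdot n^e(X-1)=BZ^n$ shows that $v_q(F)=nv_q(Z)$ for each such $q$,
and (a) follows.
\end{proof}

\subsection{Known criteria for Equation \eqref{dn}}
Part (a) below is due to Nagell \cite{Na} and Ljunggren \cite{Lj}. Part
(b) is \cite[Theorems 2 and 4]{Mi2}, in the form in which \cite{BM1}
uses it.

\begin{theorem}\label{criteria}
Let $(X,Y)$ be an integer solution of \eqref{dn} with $|X|\ge3$.
\begin{enumerate}[\rm(a)]
\item If $n=3$, then $(X,Y)=(18,7)$ or $(-19,7)$.
\item Let $n\ge5$. If $X\not\equiv0,\pm1\bmod n$, then CF~II fails and
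$r^{n-1}\equiv1\bmod n^2$ for all primes $r\mid X(X^2-1)$. Otherwise
CF~I fails.
\end{enumerate}
\end{theorem}

\subsection{Binomial series}
For $k=(k_1,\ldots,k_m)\in\Z^m$ put
\[
f_k(T)=\prod_{c=1}^m(1-\zeta^cT)^{k_c/n}(1-\zeta^{-c}T)^{-k_c/n}
      =\sum_{j\ge0}a_j(k)T^j\in1+T\K[[T]] .
\]
Then $f_{k+l}=f_kf_l$. Applying $\sigma\in G$ to the coefficients gives
a series $f_k^\sigma$ of the same shape, which converges for $|T|<1$.

\begin{lemma}\label{size}
For $j<n$ we have $n^ja_j(k)\in\Z[\zeta]$. If $|k_c|\le L$ for all $c$,
then $|\sigma(a_j(k))|\le2^{L+j}$ for all $j\ge0$ and $\sigma\in G$.
\end{lemma}

\begin{proof}
For $b\in\Z$ and $j<n$, the number $n^j\binom{b/n}{j}$ is an integer.
Indeed, it is integral at $n$ because $n\nmid j!$, and at any other
prime $p$ because $b/n\in\Z_p$. Multiplying the series gives the first
claim. On the circle $|T|=1/2$, each of the $n-1$ factors of
$f_k^\sigma$ has modulus at most $2^{L/n}$. Cauchy's inequality gives
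the second claim.
\end{proof}

The next proof imitates the usual way of counting the real zeros of an
exponential sum: divide by one term and differentiate.

\begin{lemma}\label{regular}
If $k^{(1)},\ldots,k^{(N)}\in\Z^m$ are distinct modulo $n$, then the
matrix $\bigl(a_j(k^{(i)})\bigr)_{1\le i\le N,\ 0\le j<N}$ is
invertible.
\end{lemma}

\begin{proof}
Let $R$ be the localization of $\Z[\zeta]$ at the prime $(1-\zeta)$, a
discrete valuation ring. Call a series \emph{large} if it equals
$\kappa U$ with $\kappa\in\K\setminus R$ and $U\in R[[T]]^\times$.
Since $1/\kappa$ lies in the maximal ideal of $R$, a large series stays
large when an element of $R[[T]]$ is added to it. Write
$\ell(g)=g'/g$. We have
\[
\ell(f_k)=-\frac1n\sum_{j\ge1}t_jT^{j-1},\qquad
t_j=\sum_{c=1}^mk_c(\zeta^{cj}-\zeta^{-cj}).
\]
Each $t_j$ is zero or a conjugate of $t_1$. The prime $(1-\zeta)$ is
stable under $G$, so $t_j\in t_1R$. If $k\not\equiv0\bmod n$, then
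$t_1\notin n\Z[\zeta]=(1-\zeta)^{n-1}\Z[\zeta]$, because
$\zeta,\ldots,\zeta^{n-1}$ is an integral basis. Thus $t_1/n\notin R$,
and $\ell(f_k)$ is large.

It therefore suffices to prove the following. \emph{Let
$g_1,\ldots,g_N\in\K[[T]]^\times$ be such that $\ell(g_i/g_j)$ is large
whenever $i\ne j$. If $\sum b_ig_i\equiv0\bmod T^N$ with $b_i\in\K$,
then all $b_i$ vanish.} This is clear for $N=1$. For $N>1$ and $i<N$,
write $\ell(g_i/g_N)=\kappa_iU_i$ and put
\[ \tilde g_i=(g_i/g_N)'=\kappa_iU_i\,g_i/g_N\in\K[[T]]^\times . \]
Then $\sum_{i<N}b_i\tilde g_i\equiv0\bmod T^{N-1}$. For $i\ne j$ the
series $\ell(\tilde g_i/\tilde g_j)=\ell(g_i/g_j)+\ell(U_i/U_j)$ is
large, since $\ell(U_i/U_j)\in R[[T]]$. By induction
$b_1=\cdots=b_{N-1}=0$, and then $b_N=0$ as well.
\end{proof}

\subsection{A counting lemma}
Let $(X,Y)$ solve \eqref{dn} with $|X|\ge2$. In the notation of Lemma
\ref{link}, put $\mu^k=\prod_c\mu_c^{k_c}$ and
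$\eu B_k=\prod_c(\eu A_c/\overline{\eu A}_c)^{k_c}$, and let
$\gamma_k=f_k(1/X)\in\C$. For every $\sigma\in G$,
\begin{equation}\label{power}
f_k^\sigma(1/X)^n=\sigma(\mu^k),\qquad |\sigma(\mu^k)|=1,\qquad
(\mu^k)=\eu B_k^n .
\end{equation}

\begin{lemma}\label{count}
Let $1\le s\le m$ and $S=\{\sigma_{\pm1},\ldots,\sigma_{\pm s}\}$.
There is a subgroup $\Lambda\subset\Z^m$ of index at most $n^{s+1}h^-$
such that
\[
\gamma_k\in\K\quad\text{and}\quad\sigma(\gamma_k)=f_k^\sigma(1/X)
\qquad\text{for all }k\in\Lambda,\ \sigma\in S .
\]
\end{lemma}

\begin{proof}
We take three successive kernels. The norm map from the class group of
$\K$ to that of its maximal real subfield is onto
\cite[Theorem 10.1]{Wa}, so its kernel has order $h^-$. This kernel
contains the class of every $\eu B_k$. Hence the $k$ for which
$\eu B_k$ is principal form a subgroup $\Lambda_0$ of index at most
$h^-$.

For $k\in\Lambda_0$, write $\mu^k=\varepsilon\beta^n$ with
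$\beta\in\K^\times$ and a unit $\varepsilon$. Dividing by the complex
conjugate gives
$\mu^{2k}=(\varepsilon/\overline\varepsilon)(\beta/\overline\beta)^n$,
and $\varepsilon/\overline\varepsilon$ is a root of unity by
Kronecker's theorem. As $n$ is odd, the image of $\mu^k$ in
$\K^\times/(\K^\times)^n$ lies in the subgroup generated by $\zeta$. So
$\mu^k\in(\K^\times)^n$ for $k$ in a subgroup $\Lambda_1$ of index at
most $n$ in $\Lambda_0$. For such $k$, all $n$-th roots of $\mu^k$ lie
in $\K$, and $\gamma_k$ is one of them.

By \eqref{power}, the map
$k\mapsto\sigma_a(\gamma_k)/f_k^{\sigma_a}(1/X)$ is a homomorphism from
$\Lambda_1$ to $\langle\zeta\rangle$. The common kernel $\Lambda$ of
these maps for $a=1,\ldots,s$ has index at most $n^s$ in $\Lambda_1$.
The identity for $\sigma_{-a}$ is the complex conjugate of the one for
$\sigma_a$.
\end{proof}

We combine this with the bound of Lepist\"o and Mets\"ankyl\"a (see
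\cite{Me} or the Appendix):
\begin{equation}\label{hminus}
h^-<2n\,(n/24)^{m/2}.
\end{equation}

\section{Proof of Theorems \ref{bound} and \ref{tbin}}

\begin{proof}[Proof of Theorem \ref{bound}]
We may assume $|X|\ge4$. Put
\[ s=\lceil m/10\rceil,\qquad L=\lfloor n^{3/5}/4\rfloor,\qquad
   N=10L+1, \]
so that $1\le L<N<n$, and take $S$ and $\Lambda$ from Lemma
\ref{count}.

By \eqref{hminus}, the index of $\Lambda$ is less than
$2n^3(n^{3/5}/\sqrt{24})^m$. The box $\{0,\ldots,L\}^m$ has more than
$(n^{3/5}/4)^m$ points. The ratio of the second number to the first is
$(3/2)^{m/2}/(2n^3)$, which exceeds $n$ when $n>1000$. So the box
contains distinct points $l^{(1)},\ldots,l^{(N)}$ in one coset of
$\Lambda$. The vectors $k^{(i)}=l^{(i)}-l^{(1)}$ lie in $\Lambda$, have
entries of absolute value at most $L$, and are distinct modulo $n$.
Write $f_i$ and $\gamma_i$ for $f_{k^{(i)}}$ and $\gamma_{k^{(i)}}$.

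By \eqref{power}, all conjugates of $\gamma_i$ have modulus $1$, and
$(\gamma_i)=\eu B_{k^{(i)}}$. The $\gamma_i$ have the common
denominator
\[
\eu D=\prod_{c=1}^m\eu A_c^{\,l^{(1)}_c}\,
      \overline{\eu A}_c^{\,L-l^{(1)}_c},
\qquad\text{since}\qquad
\gamma_i\eu D=\prod_{c=1}^m\eu A_c^{\,l^{(i)}_c}\,
      \overline{\eu A}_c^{\,L-l^{(i)}_c}.
\]
The norm of $\eu D$ is $Y^{mL}<|X|^{mL}$.

Let $W$ be the determinant of the matrix in Lemma \ref{regular}, and
let $(b_{ji})$ be its adjugate, which is invertible. Thus
\begin{equation}\label{adj}
\sum_{i=1}^Nb_{ji}f_i(T)\equiv WT^j\bmod T^N\qquad(0\le j<N).
\end{equation}
Put $H=N!\,2^{(L+N)N}$. Expanding the determinants and using Lemma
\ref{size}, we find that for all $\sigma\in G$,
\begin{equation}\label{cof}
n^{N(N-1)/2}\,b_{ji}\in\Z[\zeta],\qquad
\sum_{i=1}^N|\sigma(b_{ji})|\le2^{-L-N}H,\qquad |\sigma(W)|\le H .
\end{equation}
Define $\delta_j=\sum_ib_{ji}\gamma_i\in\K$ for $0\le j<N$, and
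$\delta_N=0$. For $\sigma\in S$ and $j<N$, apply $\sigma$ to the series
in \eqref{adj} and evaluate at $T=1/X$. Lemmas \ref{count} and
\ref{size} give
\begin{equation}\label{approx}
\bigl|\sigma(\delta_j)-\sigma(W)X^{-j}\bigr|
\le2^{-L-N}H\sum_{r\ge N}2^{L+r}|X|^{-r}\le2H|X|^{-N}.
\end{equation}
The final bound holds for $j=N$ too, as $|\sigma(W)|\le H$.

The $\delta_j$ do not all vanish, because $(b_{ji})$ is invertible and
$\gamma_i\ne0$. Let $j$ be the last index with $\delta_j\neq0$, so that
\[ \delta:=\delta_j=\delta_j-X\delta_{j+1}\ne0 . \]
The first expression shows that $|\sigma(\delta)|\le H$ for all
$\sigma\in G$, and that $n^{N(N-1)/2}\delta\,\eu D$ is a nonzero
integral ideal. In the second expression the main terms of
\eqref{approx} cancel, so $|\sigma(\delta)|\le3H|X|^{1-N}$ for the $2s$
elements $\sigma\in S$. Taking the norm of the ideal, we obtain
\[ 1\le n^{mN(N-1)}\,(3H)^{2m}\,|X|^{mL-2s(N-1)} . \]
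Here $2s(N-1)=20sL\ge2mL$. Also
$3H\le(6N)^N2^{11LN}\le2^{20LN}$, since $6N\le2^{9L}$. Therefore
\[ |X|^L\le n^{10LN}(3H)^2\le(16n)^{10LN}. \]
As $10N\le25n^{3/5}+10\le26n^{3/5}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tbin}]
By Lemma \ref{link}, we have $|X|\ge3$ and $Z=CY$, where \eqref{dn} and
\eqref{C} hold. If $n=3$, Theorem \ref{criteria}(a) gives $BC^3=17$ or
$-20$, which leads to the two excluded solutions. So $n\ge5$, and
Theorem \ref{criteria}(b) gives point C: the congruence extends from
primes to all divisors by multiplicativity, and $6\mid X(X^2-1)$. In
particular CF fails for $n$, and \cite{BH} gives point A.

At $n=163\cdot10^6$ we have $52\log_2(16n)<1700<n^{2/5}$, and
$n^{2/5}/\log_2(16n)$ increases with $n$. Hence Theorem \ref{bound}
yields
\begin{equation}\label{half}
|X|<2^{n/2}.
\end{equation}
By \eqref{C}, it follows that $B|C|^n\le n(2^{n/2}+1)<2^n$. Thus
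$C=\pm1$ and $B<2^n<n^n$, which proves point B.
\end{proof}

\section{Consequences for general exponents, and finiteness}
As far as odd prime factors of the exponent are concerned, the result
of \cite[Theorem 1.3]{BM1} on composite exponents is immediate from
\eqref{half}.

\begin{corollary}
Let $B,n>1$ be any integers for which \eqref{bin} has a nontrivial
solution. If an odd prime $p\nmid\varphi^*(B)$ divides $n$, then
$n<p^2$. Consequently $n$ has at most one such prime factor, counted
with multiplicity. In particular, if $n$ is odd and satisfies
\eqref{nosplit}, then $n$ is prime.
\end{corollary}

\begin{proof}
The pair $(X^{n/p},Z^{n/p})$ is a nontrivial solution for the exponent
$p$. If $X^{n/p}$ is $18$ or $-19$, then $n=p$. Otherwise \eqref{half}
gives $2^{n/p}\le|X|^{n/p}<2^{p/2}$, so $n<p^2$. Two such factors
$p\le q$ would give $n\ge pq\ge p^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
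We use the following special case of a theorem of Mignotte \cite{Mg}.
There is an effective absolute constant $c_0$ such that, for integers
$a\ge2$, $n\ge3$ and $0<x<y$, the equation $|ax^n-y^n|=1$ implies
$n\le c_0\log a$.

Let $(X,Y,n)$ solve \eqref{dn} with $|X|\ge3$. By Theorem
\ref{criteria} and \cite{BH}, we may assume $n>1000$. With
$a=n^e|X-1|$ we have $\bigl|aY^n-|X|^n\bigr|=1$ and $0<Y<|X|$. Theorem
\ref{bound} now gives $n\le c_0\log a=O(n^{3/5}\log n)$. So $n$ is
effectively bounded, and by Theorem \ref{bound} so is $X$. The claim on
\eqref{bin} follows from Lemma \ref{link}.
\end{proof}

\section{Appendix}
We recall the proof of \eqref{hminus}. By the class number formula
\cite[Theorem 4.17]{Wa},
\[
h^-=2n\prod_{\chi}\frac{|B_{1,\chi}|}{2},\qquad
B_{1,\chi}=\sum_{a=1}^{n-1}\chi(a)\Bigl(\frac an-\frac12\Bigr),
\]
where $\chi$ runs over the $m$ odd characters modulo $n$. Orthogonality
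of characters gives
\[
\sum_\chi|B_{1,\chi}|^2\le(n-1)\sum_{a=1}^{n-1}
\Bigl(\frac an-\frac12\Bigr)^2=\frac{(n-1)^2(n-2)}{12n}<\frac{mn}6 .
\]
The inequality between the arithmetic and geometric means then yields
$\prod_\chi|B_{1,\chi}/2|^2<(n/24)^m$, which is \eqref{hminus}.

\end{document}
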